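# The quasiconformal extension problem for arbitrary planar sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the maps of an arbitrary set $E\subset\mathbb C$ that extend to quasiconformal homeomorphisms of the plane. They are the power quasisymmetric maps that preserve the winding of two particles moving in $E$ by small steps. We deduce a finiteness principle: if every restriction to $N(K)$ points has a $K$-quasiconformal extension, then the whole map has a $K'(K)$-quasiconformal extension. The analogous bi-Lipschitz statements also hold. No constant depends on $E$.

## 1. Introduction

When is a map $f\colon E\to\mathbb C$ the restriction of a quasiconformal, or bi-Lipschitz, homeomorphism of $\mathbb C$? For maps of arbitrary distortion, the known answers concern special classes of sets:

- lines, circles and quasicircles (Beurling–Ahlfors [BA], Ahlfors [A], Tukia [T]);
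- the Cantor set (MacManus [M]);
- sets bounded by disjoint uniform quasicircles (Bonk [B, Proposition 5.1]);
- relatively connected sets with uniform complementary domains (Vellis; see [N, §1.5]);
- separated nets, for bi-Lipschitz maps (Dymond–Kaluža [DK]);
- pairs of circles, possibly tangent (Ntalampekos [N], who asks for which other classes of sets extension is possible);
- trees of bounded turning (Ioannidis–Vellis [IV]).

I know of no earlier criterion valid for all sets. This paper gives one.

Write $x'=f(x)$ and $E'=f(E)$. An injective map $f$ is *$H$-power quasisymmetric* if, for distinct $x,y,z\in E$,
$$\frac{|x'-y'|}{|x'-z'|}\le H\max(t^H,t^{1/H}),\qquad t=\frac{|x-y|}{|x-z|}.$$

A *pair* is a two-point subset of $E$, and its *separation* is its diameter. An *$\varepsilon$-move* replaces a pair $\{x,y\}$ by a pair $\{x,z\}$ with
$$|y-z|\le\varepsilon\min(|x-y|,|x-z|).$$
The *defect* of the move is
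$$\operatorname{Arg}\frac{z'-x'}{y'-x'}-\operatorname{Arg}\frac{z-x}{y-x},$$
where $\operatorname{Arg}$ is the principal argument. An *$\varepsilon$-loop* is a finite sequence of $\varepsilon$-moves that returns to its initial pair. Its defect is the sum of the defects of its moves, and lies in $2\pi\mathbb Z$. Defect zero means that the two particles turn around each other exactly as much as their images do.

**Theorem 1.** *Let $E\subset\mathbb C$ be any set and let $f\colon E\to\mathbb C$.*

*(a) If $f$ extends to a $K$-quasiconformal homeomorphism of $\mathbb C$, then $f$ is $H$-power quasisymmetric and all $\varepsilon$-loops have defect zero, where $H$ and $\varepsilon>0$ depend only on $K$.*

*(b) For all $H\ge1$ and $\varepsilon>0$ there are $N$ and $K$ with the following property. If $f$ is $H$-power quasisymmetric and all $\varepsilon$-loops with at most $N$ moves have defect zero, then $f$ extends to a $K$-quasiconformal homeomorphism of $\mathbb C$.*

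The problem on the sphere reduces to this one by sending a point of $E$ and its image to $\infty$. The loop condition is a quantitative relative of the van Kampen–Wu invariant of graph embeddings [W].

The next result is modelled on the finiteness principles of Whitney extension theory [F].

**Theorem 2.** *For every $K$ there are $N$ and $K'$ such that, if every restriction of $f\colon E\to\mathbb C$ to at most $N$ points extends to a $K$-quasiconformal homeomorphism of $\mathbb C$, then $f$ extends to a $K'$-quasiconformal one.*

**Theorem 3.** *A bi-Lipschitz map $f\colon E\to\mathbb C$ extends to an orientation-preserving bi-Lipschitz homeomorphism of $\mathbb C$ if and only if, for some $\varepsilon>0$, all $\varepsilon$-loops have defect zero. This is quantitative. Theorem 2 also holds for orientation-preserving bi-Lipschitz maps.*

**Corollary 4.** *Let $F$ be an orientation-preserving homeomorphism of $\mathbb C$. In each of the following cases $F|_E$ has a quasiconformal extension, quantitatively.*

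*(i) $F|_E$ is quasisymmetric and $E$ has bounded turning: any $y,z\in E$ lie in a continuum in $E$ of diameter at most $C|y-z|$.*

*(ii) For every three points of $E$, the map $F$ is isotopic relative to them to a $K$-quasiconformal map.*

Case (i) covers the trees of [IV], and also the complement of any family of disjoint open discs.

**Outline.** After two reductions (§§2–3), we use the winding data to build a quasi-isometry between the complements of $E$ and $E'$ (§4). We replace it by a homeomorphism (§5). A redrawing argument of Schaefer and Štefankovič [SS] then makes the homeomorphism quasiconformal (§6). We do not compute the constants.

**Tools.** Besides basic quasiconformal theory [H] and surface topology, we use three results.

- *Eilenberg's criterion.* A compact set $X\subset\widehat{\mathbb C}\setminus\{a,b\}$ does not separate $a$ from $b$ if $(w-a)/(w-b)$ has a continuous argument on $X$. For $b=\infty$, use $w-a$.
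- *Dehn–Nielsen–Baer* [FM, Theorem 8.8]. A homotopy equivalence between spheres with $n\ge3$ punctures that preserves the classes of simple loops around the punctures is homotopic to a homeomorphism.
- *Tukia–Väisälä* [TV], used only for Theorem 3. If a $K$-quasiconformal map of $\mathbb C$ is $L$-bi-Lipschitz on a closed set, then it agrees on that set with an orientation-preserving $L'(K,L)$-bi-Lipschitz homeomorphism of $\mathbb C$.

## 2. Necessity and consequences

An orientation-preserving homeomorphism $F$ of $\mathbb C$ is isotopic to the identity. Hence $(F(x)-F(y))/(x-y)$ has a continuous argument $\theta_F$ on the space of unordered pairs.

Suppose that $y,z$ lie in a continuum $X\subset B(y,|x-y|)$ with $F(X)\subset B(F(y),|F(x)-F(y)|)$. By continuity on $X$,
$$\text{the move }\{x,y\}\to\{x,z\}\text{ has defect }\theta_F(x,z)-\theta_F(x,y).\tag{2.1}$$
If (2.1) holds for all $\varepsilon$-moves, then all $\varepsilon$-loops have defect zero.

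A $K$-quasiconformal map is $H(K)$-power quasisymmetric. So for $\varepsilon\le\varepsilon(K)$ we can take $X=[y,z]$. This proves Theorem 1(a).

The other statements follow from Theorem 1(b).

- Power quasisymmetry involves three points, and a loop with $N$ moves involves at most $N+2$. This gives Theorem 2.
- Theorem 3 then follows from [TV].
- In Corollary 4(i), a quasisymmetric map of a connected set is power quasisymmetric [H, Chapter 11], and bounded turning supplies $X$.
- In Corollary 4(ii), power quasisymmetry is immediate. The difference $\theta_F(x,z)-\theta_F(x,y)$ is unchanged by isotopies relative to $\{x,y,z\}$, so (2.1) holds.

**Remark.** In Theorem 2, $N$ must depend on $K$. Let $f$ fix the unit circle pointwise and send $0$ to $3$. Every $N$-point restriction extends $K(N)$-quasiconformally, by pushing $0$ through the largest gap. But $f$ has no homeomorphic extension.

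**Remark.** Theorem 2 fails in $\mathbb R^3$. In a thin solid torus with coordinates $\alpha\in\mathbb R/2\pi\mathbb Z$ and $|\zeta|\le2t$, let $f(\alpha,\zeta)=(\alpha,e^{i\alpha}\zeta)$ on the circles $\zeta=0$ and $\zeta=t$. This changes their linking number, so $f$ does not extend.

Given $N$ points, choose a periodic $N$-Lipschitz function $\varphi$ with $|\varphi|\le4\pi$ and $e^{i\varphi(\alpha)}=e^{i\alpha}$ at those points. Let $\chi$ be a fixed cutoff function with $\chi=1$ on $[0,1]$ and $\chi(2)=0$. For $t\le1/(10N)$, the map $(\alpha,e^{i\varphi(\alpha)\chi(|\zeta|/t)}\zeta)$ extends the restriction and has an absolute bi-Lipschitz constant.

**Conventions.** It remains to prove Theorem 1(b). Decreasing $\varepsilon$, we assume its hypothesis for $10\varepsilon$-loops. We also assume that both angles in any $10\varepsilon$-move have absolute value less than $10^{-3}$. Constants $C,c>0$, and those implicit in $\asymp$, depend only on $H$ and $\varepsilon$. A *$t$-chain* is a finite sequence in $E$ with steps of length at most $t$.

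## 3. Short loops suffice

**Proposition 3.1.** *There are $N$ and $\varepsilon_0>0$, depending only on $H,\varepsilon$, such that if all $10\varepsilon$-loops with at most $N$ moves have defect zero, then so do all $\varepsilon_0$-loops.*

*Proof.* A *window of size $M$* is the set of pairs in a disc $B(a,Ms)$ that have separation at least $s/M$.

**Step 1.** *For $N\ge N(M,\varepsilon)$, every $\varepsilon$-loop in a window of size $M$ has defect zero.*

Take a maximal $(\varepsilon s/M)$-separated subset of $E\cap B(a,Ms)$. It has $n\le n(M,\varepsilon)$ points. Replace each point of the loop by a nearest point of this subset, obtaining a $10\varepsilon$-loop.

Each old move and its replacement lie in a loop of six $10\varepsilon$-moves. That loop has defect smaller than $2\pi$ in absolute value, hence zero. So the total defect is unchanged. The new loop decomposes into loops with at most $n^2$ moves.

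**Step 2.** *Suppose that $|x-y|=r$ and that an $(\varepsilon^2r/4)$-chain joins $x$ to $z$, where $|z-x|\ge2r/\varepsilon$. Then $\{x,y\}$ is joined to $\{x,z\}$ by $\varepsilon$-moves among these points, with separations at least $\varepsilon r/4$.*

Take the last point of the chain within $\varepsilon r/4$ of $\{x,y\}$. The nearby particle jumps to it and follows the chain to $z$. If the other particle is at $y$, it then jumps to $x$.

Now put $L=10^3/\varepsilon^2$. Call a pair in $B(a,20s)$ of separation at least $s$ *$(a,s)$-mobile* if one of its points starts an $(\varepsilon^2s/4)$-chain leaving $B(a,L^2s)$.

*Any two $(a,s)$-mobile pairs $Q_1,Q_2$ are joined by $\varepsilon$-moves in a window of size $C$ with parameters $a,s$.*

Let $x_j\in Q_j$ start the chains, and let $z_j$ be the first point of the $j$th chain outside $B(a,L^js)$. The first assertion joins $Q_j$ to $\{x_j,z_j\}$. Applied to the chain $x_1,x_2,\dots,z_2$, it also joins $\{x_1,z_1\}$ to $\{x_1,z_2\}$. The last pair is one move from $\{x_2,z_2\}$.

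**Step 3.** Let $\varepsilon_0=\varepsilon^2/(32L^2)$ and let $(P_i)$ be an $\varepsilon_0$-loop. Let $r_i$ be the separation of $P_i$, choose $a_i\in P_i$, and put $\Delta=\operatorname{diam}\bigcup P_i$. Let $s$ range over the powers of $2$ less than $\Delta/(4L^2)$.

If $r_i<4s$, follow the loop from time $i$ until a particle first leaves $B(a_i,2L^2s)$. This particle traces a $4L^2\varepsilon_0s$-chain. If $r_i<s$, let $P_i^s$ consist of the first point of this chain and its first point at distance at least $s$ from there. If $r_i\ge s$, put $P_i^s=P_i$.

Consider the square with corners $P_i^s,P_{i+1}^s,P_{i+1}^{2s},P_i^{2s}$. Either all its corners are original pairs, or $r_i,r_{i+1}<4s$ and all its corners are $(a_i,s)$-mobile.

Assign a path of moves to each side of this grid of squares. Use the original move or the constant path if both ends are original pairs, and use Step 2 otherwise. The boundary of each square is then trivial or lies in a window of size $C$.

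By Step 1, the loops at levels $s$ and $2s$ have the same defect. For small $s$ we have the original loop. For the largest $s$ the loop lies in a single window of size $C$, so its defect is zero. ∎

We rename $\varepsilon_0$ as $\varepsilon$. By compactness of normalized $K$-quasiconformal maps, we may assume that **$E$ is finite**, with at least two points.

Since all loops have defect zero, we can choose a symmetric argument
$$\theta(x,y)\in\arg\frac{x'-y'}{x-y}$$
whose increment along each $\varepsilon$-move is the defect of that move. The inverse of $f$ satisfies the same hypotheses, with other constants and with $-\theta$ in place of $\theta$.

## 4. From winding to a quasi-isometry

### 4.1. Corresponding scales

The following is a version of a construction of Bonk and Schramm [BS]. For $e\in E$ and $r$ of the form $|x-e|>0$, put
$$\sigma(e,r)=\max\{|y'-e'|:y\in E,\ |y-e|=r\}.$$
Interpolate $\log\sigma$ linearly in $\log r$ between these nodes, and use slope $1$ outside them. Then:

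- (σ1) $\sigma(e,|x-e|)\asymp|x'-e'|$.
- (σ2) $ct^{1/H}\le\sigma(e,tr)/\sigma(e,r)\le Ct^H$ for $t\ge1$.
- (σ3) $\sigma(e,r)\asymp\sigma(x,r)$ for $r\ge|x-e|$.

The first two hold at nodes by quasisymmetry, and interpolation preserves (σ2). For (σ3), each node $r\ge|x-e|$ of one function is comparable to a node of the other, with comparable value. So the difference of the logarithms is bounded at the nodes of both functions. It is linear between nodes and eventually constant.

Any right inverse of $\sigma(e,\cdot)$ has the same three properties for $f^{-1}$.

To *normalize at $(e,r)$* is to apply similarities so that $e=e'=0$ and $r=\sigma(e,r)=1$. Then $|x|$ is small, or large, exactly when $|x'|$ is. Also $f$ and $f^{-1}$ are uniformly continuous on bounded sets. These statements are quantitative, by (σ1)–(σ3).

### 4.2. Matching points of the complements

Write $d_E$ for the distance to $E$. Call $p\notin E$ and $p^*\notin E'$ *$T$-matched* if there are $e\in E$, $r>0$ and arguments
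$$\lambda(x)\in\arg\frac{x'-p^*}{x-p}\qquad(x\in E)$$
such that, with $r'=\sigma(e,r)$:

- (M1) $r/T\le d_E(p)\le|p-e|\le Tr$ and $r'/T\le d_{E'}(p^*)\le|p^*-e'|\le Tr'$.
- (M2) $|\lambda(x)-\lambda(y)|\le1$ if $|x-y|\le|x-p|/T$.
- (M3) $|\lambda(x)-\theta(e,x)|\le1$ if $|x-e|\ge Tr$.

By (M1), $|x-p|\asymp\max(r,|x-e|)$, and similarly in the target. Hence, with constants depending also on $T$,
$$|x'-p^*|\asymp\sigma(x,|x-p|)\qquad(x\in E).\tag{4.1}$$
In particular, $|x-y|/|x-p|$ is small exactly when $|x'-y'|/|x'-p^*|$ is. So being matched is symmetric in $f$ and $f^{-1}$, up to a change of $T$.

**Lemma 4.1.** *There is $T=T(H,\varepsilon)$ such that every $p\notin E$ is $T$-matched with some $p^*$.*

*Proof.* Normalize at a point of $E$ nearest to $p$, with $r=d_E(p)$, and rotate so that $p=-1$. Since $E$ misses $B(-1,1)$,
$$|\operatorname{Arg}x|\le2\pi/3\qquad\text{for }x\in E,\ 0<|x|\le1.\tag{4.2}$$

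Choose constants in the following order:

1. $b$, such that $|x'|\le2b$ implies $|x|\le1/2$;
2. $\varrho$, such that $|x'|\ge b/2$ implies $|x|\ge2\varrho$;
3. $s<b/10$, such that $|x'|\le2s$ implies $|x|\le\varepsilon\varrho/10$;
4. a sufficiently small $\tau_0\ll s$, and then a sufficiently small $\tau_1\ll\tau_0$.

Let $\mathbb A=\{s\le|w|\le b\}$. Let $Y^+$ and $Y$ be the closed $\tau_0$- and $\tau_1$-neighbourhoods of $E'$.

For $s/2\le|x'|\le2b$, the number $a(x')=\theta(0,x)+\operatorname{Arg}x$ is an argument of $x'$. If $|x'-y'|\le2\tau_0$, then $\{0,x\}\to\{0,y\}$ is an $\varepsilon$-move, and (4.2) gives $a(y')-a(x')=\operatorname{Arg}(y'/x')$. Thus $a$ extends to a continuous argument of $w$ on $Y^+\cap\mathbb A$.

Let $Y_0$ be the union of the components of $Y\cap\mathbb A$ that meet the inner circle. Put $Z=Y_0\cap\{|w|=b\}$.

**Claim.** *$|a(w_1)-a(w_2)|<2\pi$ for all $w_1,w_2\in Z$.*

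Take paths $\gamma_j^*\colon[0,1]\to Y_0$ from the inner circle to $w_j$.

Suppose first that they come within $\tau_0/4$ of each other. Then a path in $Y^+\cap\mathbb A$ joins $w_1$ to $w_2$. Its image under $\log|w|+ia(w)$ lies in a half-plane, has its ends on the boundary line, and is disjoint from its translate by $2\pi i$. So its ends are less than $2\pi$ apart.

Suppose now that the paths stay $\tau_0/4$ apart. Subdivide them finely and choose points of $E'$ within $\tau_1$ of the subdivision points. Join the preimages by segments, obtaining paths $\gamma_1,\gamma_2$. For small $\tau_1$ these are disjoint, and advancing one step on either path is an $\varepsilon$-move.

Let $\varphi,\varphi^*$ be continuous arguments on $[0,1]^2$ of $\gamma_1(t)-\gamma_2(u)$ and $\gamma_1^*(t)-\gamma_2^*(u)$. Write $\approx$ for equality up to $1/10$. Adjusting $\varphi^*$ by a multiple of $2\pi$, we have $\varphi^*-\varphi\approx\theta$ at all pairs of subdivision points.

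Let $t_j$ be the first time at which $|\gamma_j|=\varrho$. The points $\gamma_j(0)$ have modulus at most $\varepsilon\varrho/10$. Adding a common multiple of $2\pi$ to $\varphi$ and $\varphi^*$, we obtain
$$\varphi(t_1,0)\approx\operatorname{Arg}\gamma_1(t_1),\qquad\varphi(0,t_2)\approx\operatorname{Arg}\gamma_2(t_2)+m\pi$$
for an odd integer $m$.

Recall that $\operatorname{Re}(1-\zeta)>0$ when $|\zeta|\le1$ and $\zeta\ne1$. Moving to $(t_1,t_2)$ from each of these two points shows that $\varphi(t_1,t_2)$ is within $\pi/2$ of both $\operatorname{Arg}\gamma_1(t_1)$ and $\operatorname{Arg}\gamma_2(t_2)+m\pi$. By (4.2), $|m|<3$. Hence $|m|=1$.

Replacing $\gamma_j(0)$ by $0$ is an $\varepsilon$-move when the other particle has modulus about $\varrho$. Therefore
$$\varphi^*(t_1,0)\approx a(\gamma_1^*(t_1)),\qquad\varphi^*(0,t_2)\approx a(\gamma_2^*(t_2))+m\pi.$$
Along $(t_1,0)\to(1,0)\to(1,1)$ we have $|\gamma_2^*|\le|\gamma_1^*|$. Along $(0,t_2)\to(0,1)\to(1,1)$ we have the reverse inequality. So $\varphi^*(1,1)$ differs by less than $\pi/2$ from both $a(w_1)$ and $a(w_2)+m\pi$. This proves the Claim.

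Let $J=\{be^{it}:\min_Za\le t\le\max_Za\}$, or $J=\emptyset$ if $Z=\emptyset$. By the Claim, $a$ extends to a continuous argument on $Y_0\cup J$. By Eilenberg's criterion, an arc $\beta$ crosses $\mathbb A$ and avoids $Y_0\cup J$, with only its endpoints on $\partial\mathbb A$.

Let $p^*$ be the inner endpoint of $\beta$. Then $p^*\notin Y$, so (M1) holds.

Continue $\beta$ radially to $\infty$. Off this curve, choose a continuous argument $\mu$ of $w-p^*$ that equals $a(w)+\operatorname{Arg}(1-p^*/w)$ on $J$. Keep $\mu$ on $Y_0\cup(Y\cap\overline B(0,s))$. On the other components of $Y\cap\mathbb A$, redefine it as $a(w)+\operatorname{Arg}(1-p^*/w)$.

Now $\mu$ is a continuous argument of $w-p^*$ on $Y\cap\overline B(0,b)$, and it is given by this last formula on the outer circle. Put
$$\lambda(x)=\begin{cases}\mu(x')-\operatorname{Arg}(x+1),&|x'|\le b,\\ \theta(0,x)+\operatorname{Arg}(1-p^*/x')-\operatorname{Arg}(1+1/x),&|x'|>b.\end{cases}$$
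Condition (M3) is clear.

For (M2), note that $[x',y']\subset Y$ when $x',y'$ are close, and that the points $x$ with $|x'|>b$ stay a definite distance from $[-1,0]$. So each formula varies by less than $1/10$ when $|x-y|/|x-p|$ is small enough. By the definition of $a$, the two formulas agree across $|w|=b$. ∎

Fix $T$ so that Lemma 4.1 holds in both directions, and say simply *matched*. The quasihyperbolic length of a path in $\mathbb C\setminus E$ is $\int|dz|/d_E$. Let $\Delta_\gamma(x)$ be the change of $\arg(x-\zeta)$ as $\zeta$ runs along $\gamma$.

**Lemma 4.2.** *Let $p_j$ be matched with $p_j^*$ by $\lambda_j$, for $j=1,2$. Let $\gamma$ join $p_1$ to $p_2$ and have quasihyperbolic length at most $1$. Then a path $\gamma^*$ of quasihyperbolic length at most $C$ joins $p_1^*$ to $p_2^*$. Moreover, there is $\kappa=\kappa(H,\varepsilon)\in(0,1/2)$ such that*
$$\Delta_{\gamma^*}(x')=\Delta_\gamma(x)+\lambda_2(x)-\lambda_1(x)\tag{4.3}$$
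*whenever a $\kappa d_E(p_1)$-chain, possibly trivial, joins $x$ to a point outside $B(p_1,d_E(p_1)/\kappa)$.*

*Proof.* Normalize at the point and radius used to match $p_1$. Then $|p_j^*|\le C$ and $d_{E'}(p_j^*)\ge c$.

Let $\nu(x)$ be the right side of (4.3). It is an argument of $(w-p_2^*)/(w-p_1^*)$ at $w=x'$. By (M3), $|\nu(x)|<3$ for large $|x'|$. By (M2), $|\nu(x)-\nu(y)|<3$ for small $|x'-y'|$. So, for a small constant $\tau$, the function $\nu$ extends to a continuous argument on
$$\{d_{E'}\le\tau\}\cup\{|w|\ge1/\tau\}\cup\{\infty\}.$$
By Eilenberg's criterion, $p_1^*$ and $p_2^*$ are joined off this set. Following a grid of mesh $\tau/10$ gives a path $\gamma^*$ of bounded length.

The difference of the two sides of (4.3) lies in $2\pi\mathbb Z$. It vanishes for large $|x|$, and it changes by less than $2\pi$ at each step of the chain. ∎

### 4.3. Two spheres

Translate so that $0\in E$ and $f(0)=0$. Take $r_0$ very small and $r_\infty$ very large. These two numbers depend on $E$ and $f$, but no constant will depend on them.

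The *caps* are the discs $B(e,r_0)$ for $e\in E$, and the outer cap $\{|z|>r_\infty\}$ centred at $\infty$. Define
$$\rho(z)=\max(d_E(z),r_0)\cdot\max(1,|z|/r_\infty).$$
Let $S$ be the sphere with the length metric $d$ given by $|dz|/\rho$. Define $(S',d')$ in the same way from $E'$, with cap radii $\sigma(e,r_0)$ and $\sigma(0,r_\infty)$. Outside the caps these metrics are quasihyperbolic, and inside the caps they are smaller.

Outside the outer cap $\rho$ is $1$-Lipschitz. For points outside that cap,
$$d(z_1,z_2)\le t\quad\Longrightarrow\quad|z_1-z_2|+\rho(z_2)\le C(t)\rho(z_1).\tag{4.4}$$

Subdivide $[-r_\infty/2,r_\infty/2]^2$ dyadically, stopping when the side of a square is at most a tenth of $\rho$ at its centre. The resulting sides are comparable to $\rho$. Cone each square from its centre, and the exterior from $\infty$.

This gives a triangulation $\mathcal T$ of bounded degree, and $S$ is uniformly bi-Lipschitz to the corresponding surface of unit equilateral triangles. Construct $\mathcal T'$ likewise.

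Define $q\colon S\to S'$ by sending each cap to the centre of the corresponding cap, and every other point to a matched point. Define $q'\colon S'\to S$ symmetrically.

**Lemma 4.3.** *There is $A=A(H,\varepsilon)\ge1$ such that*
$$d'(qx,qy)\le A\,d(x,y)+A,\qquad d(q'qx,x)\le A,$$
*and the same holds with the roles of $S$ and $S'$ exchanged.*

*Proof.* By (4.1) and (σ2), a point lies within bounded distance of the centre of a cap exactly when its match lies within bounded distance of the corresponding centre.

If $d(x,y)\le1$, use this observation when a geodesic from $x$ to $y$ meets a cap, and Lemma 4.2 otherwise. Subdividing geodesics gives the first inequality.

For the second, use the observation if $x$ or $qx$ lies in a cap. Otherwise both $x$ and $q'qx$ are matched with $qx$. Apply Lemma 4.2 to $f^{-1}$ and a constant path. ∎

## 5. From a quasi-isometry to a homeomorphism

**Proposition 5.1.** *There is an orientation-preserving homeomorphism $F_0\colon S\to S'$ whose distance from $q$ is bounded in terms of $H$ and $\varepsilon$.*

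We choose constants
$$R_0\ll R\ll\Lambda\ll M\ll M_1,$$
each sufficiently large in terms of $H$, $\varepsilon$ and its predecessors. Constants written $C$ do not depend on these five. The word *bounded* allows dependence on them.

For a continuum $X\subset S$, let $X^*$ be the closed $10A^2$-neighbourhood of $q(X)$. It is a continuum. Sampling a path at unit steps and applying Lemma 4.3 gives:

> **(Sep)** If $y_1,y_2$ are joined by a path missing $X^*$, then $q'y_1,q'y_2$ are joined by a path at distance greater than $2A$ from $X$.

The symmetric statement holds for continua in $S'$.

### 5.1. Cutting both spheres

Let $h=d(\infty,\cdot)$. For $t=\Lambda,2\Lambda,\dots$ choose a compact connected smooth subsurface $B_t$ with
$$\{h\le t\}\subset B_t\subset\{h<t+1\}.$$
Its complementary components are discs with disjoint closures. Call them *$t$-discs*. Choose a subsurface $B_t'\subset S'$ of the same kind that contains $B_t^*$ in its interior and lies within distance $1$ of it.

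Let $U$ be a component of $S'\setminus B_t'$. By (Sep), $q'(\overline U)$ lies in a single $t$-disc $D$, at distance greater than $2$ from $\partial D$. We say that $U$ *belongs to* $D$.

If $y\in B_t'$ and $q'y\in\overline D$, then $q'y$ is within $C$ of $\partial D$. So, for a suitable $C$, the open $C$-neighbourhood $W_D$ of $q(\partial D)$ is connected and contains all such $y$. In particular, it contains $\partial U$ for each $U$ belonging to $D$.

Call $D$ *selected* if some $U$ belongs to it and the component of the layer $\{|h-t|<\Lambda/4\}$ containing $\partial D$ has diameter at most $10\Lambda$.

Fix $t$, and let $W$ be a component of the union of the sets $W_D$ over the selected $t$-discs. Then $q'(W)$ lies in one component of the layer, so $\operatorname{diam}W\le C\Lambda$.

If some $\overline U$ meets $W$, then $\partial U$ meets $W$. The disc to which $U$ belongs then has its boundary in the same layer component, so it is selected. Hence $\partial U\subset W$. It follows that $W\setminus\bigcup U$ is a connected surface whose boundary consists of circles $\partial U$.

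Cutting a surface along an arc between different boundary circles does not disconnect it. So we can join the discs $U$ belonging to each selected $D$ by disjoint bands in this surface, in the pattern of a tree. We obtain disjoint closed discs $D'$ such that
$$\partial D'\subset W,\qquad\text{and for }y\notin W:\quad y\in D'\iff q'y\in\overline D.\tag{5.1}$$

Sets $W$ from different levels are disjoint. Applying (5.1) to points of the circles $\partial D'$ shows that the discs $D'$ are nested exactly as the selected discs $D$ are. Their boundaries therefore cut $S$ and $S'$ into corresponding compact *pieces* $P$ and $P'$.

The closed complementary discs of a piece are its *holes*. Each has boundary of diameter at most $C\Lambda$. Let $\pi\colon S\to P$ fix $P$ and send the interior of each hole to one point of its boundary. Define $\pi'$ likewise. From (5.1),
$$d(\pi x,\pi y)\le d(x,y)+C\Lambda,\qquad d'(\pi'qx,q\pi x)\le C\Lambda,\tag{5.2}$$
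and the symmetric estimates hold too.

**Lemma 5.2.** *There is $L=C\Lambda$ with the following property. If $X\subset S$ is a continuum of diameter at most $R$, then all points of a piece $P$ at distance greater than $L$ from $X$ lie in one component of $S\setminus X$. The same holds for $P'$ and continua in $S'$ of diameter at most $R_0$. The piece containing $\infty$ has diameter at most $10\Lambda$.*

*Proof.* Suppose that $x\in P$, that $d(x,X)>5\Lambda$, and that the component $V$ of $S\setminus X$ containing $x$ does not contain $\infty$. We show that $P\subset V$.

Put $m=\max_Xh$. On $V$ we have $h\ge m-R+d(\cdot,X)$. Choose a level $t\in[m+\Lambda/2,m+3\Lambda/2)$. Its layer misses $X$, and the part of the layer in $V$ has diameter at most $5\Lambda$.

Since $h(x)>t+3\Lambda$, the point $x$ lies deep inside a $t$-disc $D$ with $\overline D\subset V$. The point $qx$ lies in some $U$ belonging to $D$. So $D$ is selected, and $P\subset\overline D\subset V$.

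This proves the first assertion. Taking $X=\{\infty\}$ proves the last.

For a continuum $X\subset S'$ of diameter at most $R_0$, apply the first assertion to $X^*\subset S$. Then use (Sep) and the fact that every point of $P'$ lies within $C\Lambda$ of $q(P)$. ∎

Fix orientation-preserving homeomorphisms $\partial D\to\partial D'$. To prove Proposition 5.1, it suffices to extend them over each piece to a homeomorphism $P\to P'$ at bounded distance from $q$.

If $\operatorname{diam}P\le M_1$, any orientation-preserving extension will do. **From now on, fix a piece with $\operatorname{diam}P>M_1$.**

### 5.2. A pseudometric in which small balls lie in small discs

For $X$ as in Lemma 5.2, call the component given there *big*. Its complement is the *hull* $\widehat X$. The hull is a continuum, and $\widehat X\cap P$ lies within $L$ of $X$.

Since $P$ is large, it has a point far from any two such continua. So any two big components meet. This has two consequences.

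- If $X_1\subset\widehat X_2$, then $\widehat X_1\subset\widehat X_2$. Indeed, the big component for $X_2$ misses $X_1$.
- Disjoint continua have nested or disjoint hulls. Indeed, if each lies in the big component of the other, then $\widehat X_2$ is connected, misses $X_1$, and so lies in the big component for $X_1$.

Define
$$\delta(x,y)=\min\bigl(R_0,\ \inf\{\operatorname{diam}X:x,y\in\widehat X\}\bigr),$$
and define $\delta'$ on $S'$ likewise. The two properties above give the triangle inequality. Taking $X$ to be a geodesic gives $\delta\le d$.

By (Sep), $q(\widehat X)\subset\widehat{X^*}$ whenever $\operatorname{diam}X^*\le R_0$. Therefore
$$\delta'(qx,qy)\le C\delta(x,y)+C,\tag{5.3}$$
and likewise for $q'$. It is essential that $C$ does not depend on $R_0$ or $\Lambda$.

**Lemma 5.3.** *For $0<s\le R_0/10$, every open $\delta$-ball of radius $s$ lies in a closed topological disc of $\delta$-diameter at most $7s$. The same holds for $\delta'$.*

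*Proof.* Let $x$ be the centre. Consider all continua $X$ with $\operatorname{diam}X<s$ and $x\in\widehat X$. Let $a_0>0$ be a lower bound for the areas of $d$-balls of radius $s/2$. Choose $X_0$ in this family so that the area of $\widehat X_0$ is within $a_0/2$ of the supremum.

If $d(X,X_0)>s$, the two hulls are nested. Suppose that $\widehat X_0\subset\widehat X$. Then $\widehat X$ contains the $s$-neighbourhood of $X_0$. That neighbourhood contains a ball of radius $s/2$ in the big component for $X_0$, contradicting the choice of $X_0$.

So every $X$ in the family lies in $\widehat X_0$ or in the closed $2s$-neighbourhood of $X_0$. Enclose that neighbourhood in a connected smooth subsurface of diameter at most $7s$. Its hull is the required disc. ∎

Triangulate $S$ finely and map the vertices by $q$. Extend over edges and then triangles, inside the discs given by Lemma 5.3. We get a continuous map $u\colon S\to S'$ with $\delta'(ux,qx)\le C$. Construct $v\colon S'\to S$ from $q'$ in the same way.

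The same cell-by-cell construction on prisms shows that $C$-close maps from a circle or a surface are homotopic, with tracks of diameter at most $C'$ in these pseudometrics. This applies to $vu$ and the identity, and to $uv$ and the identity. All these constants are much smaller than $R_0$.

### 5.3. Orientation

**Lemma 5.4.** *The map $u$ has degree $1$.*

*Proof.* The piece $P$ does not contain $\infty$. So $\partial D\subset P\subset\overline D$ for a selected disc $D$. Take $w\in\partial D$. By (4.4), $P$ has Euclidean diameter at most $C(\Lambda)\rho(w)$.

If $\rho\ge\rho(w)/M^4$ on $P$, then $P$ is covered by $C(\Lambda,M)$ unit $d$-balls. This contradicts $\operatorname{diam}P>M_1$. So, after rescaling, there is $z\in P$ with $\rho(z)=1$, while $\rho(w)\ge M^4$. Choose $x\in E$ with $|x-z|\le1$.

Let $X$ be a continuum of $d$-diameter at most $R$, and put $s=\min_X\rho$. From (4.4) we get two facts.

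(a) If $s\ge M$, then $d(z,X)>L$. So the big component contains the Euclidean disc $B(x,\min(s,M^3)/2)$, which misses $X$.

(b) If $s\le M^3$, then $d(w,X)>L$ and $w$ lies outside the convex hull of $X$. So the big component contains $\infty$, and $\widehat X$ has Euclidean diameter at most $C(R)s$.

Let $r\in[M^2,2M^2]$. By (a) and (b),
$$\delta(x,\zeta)=R_0\ \text{ if }|\zeta-x|\ge r,\qquad\delta(\infty,\zeta)=R_0\ \text{ if }|\zeta-x|\le r.\tag{5.4}$$

Next, *a $\kappa^2r$-chain joins $x$ to a point outside $B(x,r/\kappa^2)$.* Suppose not. Take the union of the closed discs of radius $\kappa^2r/2$ about the points reachable from $x$, and let $X$ be its outer boundary. Then $\rho=\kappa^2r/2$ on $X$, and $X$ has $d$-diameter at most $C\le R$. It separates $x$ from $\infty$. But (a) and (b) place both points in the big component, a contradiction.

In particular $r$ exceeds the least distance between points of $E$. Since $r_0$ is tiny, we can choose $r$ so that the circle $\gamma=\partial B(x,r)$ misses the caps.

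Cut $\gamma$ at points $p_i$ into arcs of quasihyperbolic length at most $1$. Apply Lemma 4.2 to each arc, with $p_i^*=qp_i$. Formula (4.3) holds at $x$ for every arc. If $d_E(p_i)<\kappa r$, use the trivial chain. Otherwise use the chain just found.

Summing (4.3), we see that the resulting loop $\gamma^*$ winds once around $x'=qx$. By (5.3) and (5.4), $u\circ\gamma$ is homotopic to $\gamma^*$ away from $x'$ and $\infty$. For the same reason, $u$ maps the inside of $\gamma$ away from $\infty$ and the outside away from $x'$. Hence $\deg u=1$. ∎

### 5.4. A homeomorphism of the piece

**Step 1: punctures.** Among the vertices of the triangles meeting $P$, take a maximal $M$-separated set $Y$. It has at least three points. For $y\in Y$, let $\bar y$ be a vertex of $\mathcal T'$ nearest to $qy$, and put $Y'=\{\bar y:y\in Y\}$.

A point of $\widehat X$ within $C\Lambda$ of the piece is within $L+C\Lambda$ of $X$. Since $M\gg\Lambda$, distinct points of $Y$ therefore have $\delta$-distance $R_0$. The same holds for $Y'$.

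For $c\ll R_0$, Lemma 5.3 gives disjoint discs containing the $\delta$-balls of radius $c$ about the points of $Y$. Let $\Sigma(c)$ be the complement of their interiors. It is a deformation retract of $S\setminus Y$. Define $\Sigma'(c)$ likewise.

Choose $1\ll c_1\ll c_2\ll R_0$. Then
$$\Sigma(c_2)\subset\Sigma(c_1),\qquad u(\Sigma(c_2))\subset\Sigma'(c_1),\qquad v(\Sigma'(c_1))\subset S\setminus Y.$$
The homotopy from $vu|_{\Sigma(c_2)}$ to the inclusion avoids $Y$. The symmetric statements also hold. So $u|_{\Sigma(c_2)}$ is a homotopy equivalence to $S'\setminus Y'$.

The map $u$ sends the disc removed around $y$ into a disc around $\bar y$ of $\delta'$-diameter much less than $R_0$. Redefine $u$ there by coning to $\bar y$. Now $u^{-1}(\bar y)=\{y\}$, the degree is still $1$, and $\delta'(ux,qx)<R_0$ for all $x$.

The local degree at each $y$ is thus $1$. By the Dehn–Nielsen–Baer theorem, $u\colon S\setminus Y\to S'\setminus Y'$ is homotopic to a homeomorphism $\Phi$. It preserves orientation and extends by $\Phi(y)=\bar y$.

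**Step 2: control of $\Phi$.** Put $\hat d(x,y)=d(\pi x,\pi y)$, and define $\hat d'$ likewise. Call a set *small* if it has bounded diameter in the relevant one of these pseudometrics.

By (5.2), holes are small, sets of bounded diameter are small, and $q$ maps small sets to small sets. A hull is small too: either it lies in one hole, or it meets the boundary of every hole that it meets. Hence $\hat d'(ux,qx)$ is bounded.

Every point is joined to $Y$ by a small path. Consequently:

> **(Fill)** An open set that misses $Y$ and has small boundary is small. The same holds for $Y'$.

We construct an ideal triangulation $\mathcal I$ of $S\setminus Y$ with small triangles. At each vertex of $\mathcal T$ outside $Y$, choose an edge leading closer to $Y$ in the graph metric. The resulting trees are small, because a shortest path to $Y$ stays in one hole until it is near $P$, and has bounded length after that.

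Contract the trees. The remaining edges become disjoint small arcs with endpoints in $Y$, and they cut the sphere into discs with at most three sides. Delete the inessential arcs and keep one arc from each isotopy class. This gives $\mathcal I$, whose triangles are small by (Fill). Construct $\mathcal I'$ on $S'\setminus Y'$ in the same way.

Give $S'\setminus Y'$ a complete hyperbolic metric of finite area in which the edges of $\mathcal I'$ are geodesics. Isotope $\Phi$ so that it maps the edges of $\mathcal I$ to geodesics.

For an edge $\alpha$ of $\mathcal I$, suitable lifts of $\Phi(\alpha)$ and $u(\alpha)$ have the same ideal endpoints. So $\Phi(\alpha)$ is an edge of $\mathcal I'$, or it crosses only edges that $u(\alpha)$ meets. Since $u(\alpha)$ is small, so is $\Phi(\alpha)$.

By (Fill), the image of each triangle is small. Since $\Phi(y)=\bar y$ at its vertices, $\hat d'(\Phi x,qx)$ is bounded on $S$.

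**Step 3: the holes.** Let $O_i$ and $O_i'$ be the corresponding holes of $P$ and $P'$. The discs $\Phi(O_i)$ and $O_i'$ are small and at bounded $\hat d'$-distance from each other.

Choose distinct interior points $a_i\in\Phi(O_i)$ and $b_i\in O_i'$. Join $a_i$ to $b_i$ by a small arc that avoids the other chosen points.

Each selected disc $D$ contains a unit ball within distance $C$ of $\partial D$, centred at a point of some $q'(\partial U)$. So a bounded subset of $S$ meets the boundaries of only boundedly many holes of $P$. Hence each arc meets only boundedly many others.

Colour the arcs with boundedly many colours, so that arcs of one colour are disjoint. For each colour in turn, push $a_i$ to $b_i$ within thin disjoint neighbourhoods of the arcs that avoid the other chosen points. The composition $\psi$ has bounded $\hat d'$-displacement, and $\psi(a_i)=b_i$ for all $i$.

Before applying $\psi$, shrink each $\Phi(O_i)$ towards $a_i$, so that $\psi$ carries it into the interior of $O_i'$. Afterwards, expand its image onto $O_i'$ with the prescribed boundary map. Both adjustments can be supported in disjoint, slightly larger discs. These discs are small.

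The resulting homeomorphism maps $P$ onto $P'$ with the prescribed boundary values. Its $\hat d'$-distance from $q$ is bounded. By (5.2), its $d'$-distance from $q$ is bounded on $P$. This proves Proposition 5.1. ∎

## 6. From a homeomorphism to a quasiconformal map

The map $F_0$ may still twist arbitrarily much within bounded regions. We remove this twisting with the redrawing move of Schaefer and Štefankovič [SS].

Let $G_1$ be the image under $F_0$ of the $1$-skeleton of $\mathcal T$, and let $G_2$ be the $1$-skeleton of $\mathcal T'$. Perturb $F_0$ so that these graphs meet in finitely many transverse crossings, away from vertices.

Since $F_0$ is a quasi-isometry, each edge meets boundedly many distinct edges of the other graph. Also, every vertex is within bounded graph distance of a crossing. Otherwise a large ball of one graph would lie in a single triangle of the other.

For each pair of edges that cross, declare one of their crossings a vertex of both graphs. This cuts the edges into *arcs*. Each arc is crossed by at most $m$ distinct arcs, where $m$ is bounded.

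**The redrawing move.** Suppose that an arc $e$ has at least $2^m$ crossings. List the crossing arcs in order along $e$. Two initial segments of this list contain each arc with the same parity. So some segment of $e$ is crossed at least once, and is crossed by each arc an even number of times.

Enclose this segment in a thin disc $Q$. Choose coordinates in which $Q$ is round, $e\cap Q$ is the horizontal diameter, and the other strands are vertical chords.

An arc $g$ with $2n$ chords meets $\partial Q$ at points $1,\dots,4n$, numbered along $g$. Delete its chords and its outer parts from $4i-2$ to $4i-1$. Insert the images of these outer parts under inversion in $\partial Q$ followed by reflection in the diameter. These images join $4i-3$ to $4i$ inside $Q$.

Do this for every $g$. The new arcs are simple, have disjoint interiors, and meet $\partial Q$ half as often as before. Reroute $e$ along the semicircle with fewer crossings. The total number of crossings decreases, and no new pair of arcs crosses.

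**Conclusion of the proof of Theorem 1(b).** Repeat the move until every arc has fewer than $2^m$ crossings.

Each $G_j$ remains embedded and is unchanged near its vertices. Since it is connected, there is an orientation-preserving homeomorphism $\phi_j$ of the sphere taking the old drawing to the new one. Put $F_1=\phi_2^{-1}\phi_1F_0$.

Because we pinned one crossing for each crossing pair of edges, exactly the same pairs of edges meet under $F_1$ as under $F_0$. Each edge now has boundedly many intersection points.

From any vertex of $\mathcal T$, follow a bounded edge path to an edge whose image meets $G_2$. The images of this path under $F_0$ and $F_1$ both have bounded diameter, and they meet a common edge of $\mathcal T'$. So $F_1$ is at bounded distance from $F_0$ on vertices. The same holds for the inverses.

Overlay $F_1(\mathcal T)$ and $\mathcal T'$. The overlay graph is connected, and it cuts each triangle of either triangulation into boundedly many cells. Two barycentric subdivisions give a common refinement $\mathcal T''$ with the same property.

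Make the triangles of $\mathcal T''$ equilateral. Map the subcomplex belonging to each triangle of $\mathcal T$ piecewise linearly onto that triangle, dividing its sides into equal parts. Only boundedly many combinatorial types occur, so these maps can be chosen uniformly bi-Lipschitz. They agree along edges. Do the same for $\mathcal T'$.

Composing, we obtain an orientation-preserving, uniformly bi-Lipschitz map $F_2\colon S\to S'$ at bounded distance from $q$. Both metrics are conformal, so $F_2$ is $K_0(H,\varepsilon)$-quasiconformal.

Finally, $q(e)=e'$ for $e\in E$, and $q(\infty)=\infty$. Hence, for some $C_0=C_0(H,\varepsilon)$,
$$|F_2(e)-e'|\le C_0\,\sigma(e,r_0),\qquad|F_2(\infty)|\ge\sigma(0,r_\infty)/C_0.$$
For small enough $r_0$ and large enough $r_\infty$, the discs $B(e',2C_0\sigma(e,r_0))$ and $\{|w|>\sigma(0,r_\infty)/(2C_0)\}$ are pairwise disjoint. A uniformly quasiconformal map supported in these discs moves each $F_2(e)$ to $e'$, and $F_2(\infty)$ to $\infty$.

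The composition is a $K(H,\varepsilon)$-quasiconformal homeomorphism of $\mathbb C$ that extends $f$. ∎
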